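\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sR}{\mathcal R}
\newcommand{\sV}{\mathcal V}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Sec}{Sec}
\renewcommand{\Im}{\operatorname{Im}}
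\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\title[Stable K3 pairs and the Mori fan]{Stable K3 pairs and the Mori fan of the Dolgachev--Nikulin--Voisin family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the birational geometry of the Dolgachev--Nikulin--Voisin family governs stable degenerations of polarized K3 surfaces in every degree $2d$. Over the standard cusp, the normalized KSBA moduli space of K3 surfaces with a divisor in the polarization is toric, and its fan is the secondary fan of this family. For square free $d$, we deduce that the universal K3 surface extends canonically over every toroidal compactification that dominates the Gross--Hacking--Keel--Siebert compactification.
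\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{section intro}

Gross, Hacking, Keel, and Siebert \cite{GHKS} proposed to compactify the moduli space $F_{2d}$ of polarized K3 surfaces by means of its mirror, the Dolgachev--Nikulin--Voisin (DNV) family. A model $\sY$ of this family is a type III Kulikov degeneration whose generic fiber $\sY_\eta$ has Picard rank $19$. The nef cones of all models form the Mori fan, and from it one derives a semitoric compactification of $F_{2d}$, the GHKS compactification. In degree $2$ these fans were analyzed in \cite{HL22,HLL20,HL25}. The motivation for that work is the expectation that they describe degenerations of polarized K3 surfaces. In particular, the modularity of the GHKS compactification is singled out as the final aim in \cite{HLL20}.

In this article we confirm this expectation by studying pairs $(X,H)$, where $(X,L)$ is a polarized K3 surface and $H\in|L|$. Their moduli space has a KSBA compactification $\overline P_{2d}$ which involves no choices. Let $N$ be the hyperbolic lattice at the standard zero-dimensional cusp of $F_{2d}$. A rational polyhedral cone $\sigma$ of full dimension in the closed positive cone of $N$ defines a toric germ $S_\sigma$ mapping to the Baily--Borel compactification. Let $\sP_\sigma\to S_\sigma$ be the normalized closure in $S_\sigma\times\overline P_{2d}$ of the family of linear systems $|L|$. Our main result is the following, see Theorems~\ref{theorem fans} and~\ref{theorem ghks}.

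\begin{maintheorem}
Let $d\ge1$ and let $\sY$ be a model of the DNV family of degree $2d$. There is an isometry $N\cong\Pic(\sY_\eta)$ with the following properties, where $\sigma$ is any cone as above inside the nef cone of $\sY_\eta$.
\begin{enumerate}
\item The morphism $\sP_\sigma\to S_\sigma$ is toric. It is given by the restriction $\Pic(\sY)_\Q\to\Pic(\sY_\eta)_\Q$ and by the part of the secondary fan of $\sY$ that lies over $\sigma$.
\item Consider an arc in $\sP_\sigma$ whose orders of vanishing are given by a class $w$ over the interior of $\sigma$. If $w$ is ample on a model $\sY'$, then the stable limit is a union of $2d$ planes, glued according to the dual complex of the central fiber of $\sY'$. At a general point of the line dual to a double curve $D$, the degeneration has the equation $xy=t^{w.D}$.
\item Let $d$ be square free and let $\Sigma$ be an admissible fan refining the GHKS semifan. At a sufficiently divisible level, the universal K3 surface extends to a flat projective family of slc surfaces with trivial dualizing sheaf over the toroidal compactification defined by $\Sigma$. These families are compatible with all refinements of $\Sigma$.
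\end{enumerate}
\end{maintheorem}

On the movable cone, the secondary fan arises from the Mori fan by deleting the walls of type I flops, see Definition~\ref{definition secondary fan}. For a fixed smooth fan, the existence of some extension of the universal family is a general fact, see Lemma~\ref{lemma extension}. The content of (3) is that the cones need not be simplicial and that one family serves for all refinements. We do not treat the other zero-dimensional cusps, which exist only if $d$ is not square free. When the GHKS semifan is not a fan, we do not claim that the family descends to the semitoric space itself.

For abelian varieties, the corresponding picture is due to Alexeev \cite{Ale02} and, in terms of the mirror, to Zhu \cite{Zhu18}. Part (1) is the K3 analogue of a conjecture of Hacking--Keel--Yu \cite{HKY20}, which Alexeev--Arg\"uz--Bousseau \cite{AAB24} proved for log Calabi--Yau surfaces. The space $\overline P_2$ was described by Laza \cite{Laz16}. A stable pair compactification of $F_2$ with explicit semifan is given in \cite{AET23}. It is dominated by the GHKS compactification \cite{HLL20}. Alexeev and Engel \cite{AE23} construct semitoroidal stable pair compactifications in all degrees, but leave the description of their semifans open. The unpublished manuscript \cite{GHKS}, for which we rely on the accounts in \cite{HL22,HLL20}, constructs a family near the cusp starting from $\sY$. We do not use that construction.

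Our argument runs in the opposite direction and builds $\sY$ out of a degeneration of $(X,H)$. It uses two ideas from elsewhere. The first is the construction of valuatively independent bases over a discretely valued field by Blum and Liu \cite{BL26}, which we extend to toric bases. The second is the relation between Milnor fibers of cusps and symplectic Looijenga pairs \cite{Sym03,EF21,AET23,AAB24}.

\subsection*{Outline of the paper}
Section~\ref{section fans} introduces the fans and the charts $S_\sigma$. In Section~\ref{section theta} we construct bases of sections of $L$ that play the role of theta functions. They provide the torus action on $\sP_\sigma$ in Section~\ref{section toric}. In Section~\ref{section planes} we find strata of $\sP_\sigma$ that parametrize unions of planes and quadrics. Section~\ref{section mirror} turns the Milnor fibers at their vertices into Looijenga pairs. In Section~\ref{section flops} these pairs are glued to the central fiber of a model of the DNV family, and walls are matched with flops. This proves (1) and (2). Part (3) is proven in Section~\ref{section ghks}.

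\subsection*{Notation}
We work over $\C$ and put $g:=d+1$, so that $h^0(L)=g+1$. Polarized K3 surfaces may have ADE singularities. A Looijenga pair is a smooth rational surface with an anticanonical cycle of rational curves. It is \emph{generic} if it has no $(-2)$-curves outside the cycle.

\section{Fans and charts}\label{section fans}

\subsection{Models of the DNV family}\label{section models}

We recall some facts from \cite[\S\S3--5]{FS86} and \cite[Section~2]{HL22}. Take a triangulation of the sphere with $2d$ triangles, hence $g+1$ vertices. Loops and multiple edges are allowed. Suppose we are given a Looijenga pair for each vertex, with one boundary curve for each incident half-edge. Assume the \emph{triple point formula}: the degrees of the normal bundles of the two curves belonging to an edge add up to $-2$. After deforming the pairs, one can glue them to a maximal $d$-semistable surface $Y=Y_0\cup\dots\cup Y_g$, a combinatorial K3 surface in the sense of \cite{HL25}. It is the central fiber of a \emph{maximal} Kulikov model $\sY$, not necessarily projective, for which
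\begin{equation}\label{eq pic}
\Pic(\sY)=\Big\{(\beta_j)\in\bigoplus_j\Pic(Y_j^\nu)\ \Big|\ \text{the degrees agree along each double curve}\Big\}.
\end{equation}
This group has rank $19+g$. The restriction $r:\Pic(\sY)\to\Pic(\sY_\eta)$ is surjective, its kernel is generated by the $Y_j$, and $r(\beta)^2=\sum\beta_j^2$. We have
\[
\Pic(\sY_\eta)\cong U\oplus E_8(-1)^{\oplus2}\oplus\langle-2d/k^2\rangle,
\]
where $k$ is the index of $Y$. If $k=1$ and $\sY$ is projective, then $\sY\to\Spec\C[[t]]$ is a \emph{model of the DNV family} of degree $2d$. Such models exist in every degree. In general, by the Torelli theorem, $\sY_\eta$ is a base change of degree $k$ of the DNV family of degree $2d/k^2$.

\begin{lemma}\label{lemma projective}
Let $\sY$ be a maximal Kulikov model. Suppose that the nef classes with positive square on every $Y_j^\nu$ contain a nonempty open subset of $\Pic(\sY)_\R$. Then the classes in this subset are ample.
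\end{lemma}
\begin{proof}
A rational class in the subset is semiample \cite{SB83}. Its contraction $\sY\to\overline\sY$ contracts no component $Y_j$, and all contracted curves are numerically trivial. So it is small, and $\overline\sY$ is a projective $\Q$-factorial terminal minimal model of $\sY_\eta$. The standard resolution of the base change of a DNV model is a regular projective minimal model. Minimal models are connected by flops, and flops preserve regularity \cite{Kol89}. Thus $\overline\sY$ is regular and the contraction is an isomorphism.
\end{proof}

Now let $\sY$ be a model of the DNV family. We only consider classes $\omega$ for which $r(\omega)$ is ample, and we pass to closures when speaking of fans. The classes that are nef on some model form a convex cone $\Mov$, and the nef cones of the models are the maximal cones of the \emph{Mori fan}. For a log canonical (lc) place $v$ of $(\sY,Y)$, let $o_v(\omega)$ be the asymptotic order of vanishing of $\omega$ along $v$. By the minimal model program, $o_v$ is convex and locally piecewise linear, and
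\begin{equation}\label{eq zariski}
\omega=\omega^++\sum_j n_jY_j,\qquad n_j=o_{Y_j}(\omega),\qquad o_v(\omega)=o_v(\omega^+)+\sum_jn_j\,v(Y_j)
\end{equation}
with $\omega^+\in\Mov$. If $n_j>0$, then $(\omega^+|_{Y_j})^2=0$ on every model on which $\omega^+$ is nef.

\begin{definition}\label{definition secondary fan}
The \emph{secondary fan} $\Sec(\sY)$ is the fan whose maximal cones are the maximal cones on which all functions $o_v$ are linear.
\end{definition}

By the negativity lemma, $o_v$ bends along an interior wall of the Mori fan exactly when the center of $v$ lies in the flopping locus. So type II flops give walls of $\Sec(\sY)$ and type I flops do not, in agreement with the secondary fan of \cite{HKY20,HL22}.

\subsection{Charts at the cusp}\label{section charts}

Write $F_{2d}=\Gamma\backslash\mathbb D$. For $\ell\ge3$, let $F(\ell)$ be the quotient by the principal congruence subgroup $\Gamma(\ell)$. It carries a family of polarized K3 surfaces. \emph{Raising the level} means replacing $\ell$ by a multiple. The \emph{standard cusp} is given by a primitive isotropic vector $\delta$ of divisibility one in $L^\perp$. For square free $d$ it is the only zero-dimensional cusp. Its lattice is
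\[
N:=\{\delta,L\}^\perp/\Z\delta\cong U\oplus E_8(-1)^{\oplus2}\oplus\langle-2d\rangle.
\]
Let $C\subset N_\R$ be the positive cone. If the holomorphic two-form is normalized by $\int_\delta\Omega=1$, then $\Im\Omega$ defines a class in $C$.

\begin{lemma}
Let $\sigma\subset\overline C$ be a rational polyhedral cone of full dimension. For $\ell\gg0$ it is a cone of a $\Gamma(\ell)$-admissible fan.
\end{lemma}
\begin{proof}
Choose $m_0,\dots,m_k\in C\cap N$ with $\sigma=\{x\mid m_0.x\le m_i.x\text{ for all }i\}$. The domains of linearity of the minimum of all translates of the $m_i$ form an admissible fan, see \cite[Section~4]{Loo14}. Let $\lambda$ be one of finitely many integral generators of $\sigma$. The set of $x\in\overline C\cap N$ with $m_i.x<m_0.\lambda$ is finite and does not contain $\lambda$. For $\ell\gg0$ it contains no vector congruent to $\lambda$ modulo $\ell$, hence no translate of $\lambda$. Then the domain on which $m_0$ is minimal is $\sigma$.
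\end{proof}

\begin{setup}\label{setup chart}
Let $S=S_\sigma$ be the henselization of such a toroidal compactification at the point given by $\sigma$. We identify it with the henselization of the affine toric variety $U_\sigma$ at its fixed point, and we also view it as an analytic germ. Let $M$ be the character lattice and $S^\circ$ the complement of the boundary. Let $\K$ be the function field and $A=\C[[\sigma^\vee\cap M]]$ the completed local ring. Let $X\to S^\circ$ be the family of K3 surfaces. As $S^\circ$ has the homotopy type of a torus, raising the level kills the Brauer obstruction to representing the polarization by a line bundle $L$. We put $E_n:=H^0(X,L^n)$.
\end{setup}

\subsection{Stable pairs}\label{section stable pairs}

The pairs $(X,\varepsilon H)$ with $H\in|L|$ and $0<\varepsilon\ll1$, together with their stable limits, form a proper Deligne--Mumford stack with projective coarse space $\overline P_{2d}$, see \cite{KX20} and \cite[Section~3]{AET23}. In a limit, $X$ is slc with trivial dualizing sheaf, and $H$ is an ample Cartier divisor that contains no lc center. We define $\sP_\sigma$ as the normalization of $S\times\overline P_{2d}$ in the projective bundle $|L|\to S^\circ$.

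We need two results on Kulikov models.
\begin{enumerate}
\item[(K1)] After a base change, a one-parameter degeneration of pairs has a \emph{divisor model}. This is a Kulikov model $\sK$ with simple normal crossing central fiber on which $H$ is nef and contains no stratum. The ample model of $H$ is the stable model. See \cite[Theorem~2.11]{Laz16} and \cite[Section~3]{AE23}.
\item[(K2)] Let $\gamma$ be the underlying arc in $S$, with $z^m\circ\gamma$ of order $\langle m,\lambda\rangle$ for some $\lambda\in C$. Extend $\gamma$ to the germ $W$ of a polydisc with coordinates $(t,y)$ so that every $z^m$ pulls back to $t^{\langle m,\lambda\rangle}$ times a unit. Then $(\sK,\sO(H))$ extends to a family over $W$ which is locally trivial over $t=0$ and whose ample model over $t\ne0$ is the pullback of $(X,L)$.
\end{enumerate}
The second statement is the theorem of Friedman and Scattone that the period map identifies the smoothing component of a Kulikov surface with a germ of the cyclic cover of the partial toroidal compactification given by $\lambda$. See \cite[\S5]{FS86} and \cite[Sections~4 and~7]{AE23}.

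\section{Theta bases}\label{section theta}

\subsection{Extending models}

A \emph{Calabi--Yau model} of a polarized K3 surface over a discretely valued field is a normal projective model $\sX$ with reduced special fiber $X_0$ such that $(\sX,X_0)$ is lc and $K_\sX\sim0$. It comes with an extension of $L$ to an ample $\Q$-Cartier Weil divisor. We call the modules $H^0(\sX,nL)$ its \emph{lattices}. The next lemma is in the spirit of \cite{KX20,BL26}.

\begin{lemma}\label{lemma extension}
Let $B$ be a smooth variety, $D\subset B$ a simple normal crossing divisor, and $(X,L)$ a family over $B\setminus D$ pulled back from $F(\ell)$. Fix a Calabi--Yau model at each generic point of $D$. These data extend to a flat projective family $\pi:\sX\to B$ of slc surfaces with trivial dualizing sheaf, on which $L$ is an ample $\Q$-Cartier Weil divisor. For $n\ge1$ the sheaves $\pi_*\sO(nL)$ are locally free and commute with base change.
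\end{lemma}
\begin{proof}
Local freeness implies that the extension is unique, so we may work locally on $B$. The data define a family with canonical total space over an open set $B'$ whose complement has codimension at least two. Its Hodge bundle extends to a line bundle on $B$. Let $\Omega$ be a generator. Near a general point of $D$, the norm $\int\Omega\wedge\overline\Omega$ is bounded below and grows at most like a power of the logarithm, since the models are lc with reduced fibers. Hence $\Omega$ generates the canonical extension of the Hodge bundle, and the growth estimate holds everywhere \cite{CKS86}. So for any local coordinates with $D\subset\{x_1\cdots x_k=0\}$ and any $\epsilon>0$, the form
\begin{equation}\label{eq l2}
(x_1\cdots x_k)^{\epsilon-1}\,\Omega\wedge dx_1\wedge\dots\wedge dx_k\quad\text{is square integrable.}
\end{equation}

Choose a projective compactification over $B$, and let $\sX_1$ be a $\Q$-factorial terminal model of it which is crepant over $B'$ \cite{BCHM10}. Let $E$ be the sum of the prime divisors over $B\setminus B'$. By \eqref{eq l2}, the divisor of $\Omega\wedge dx$ is effective, and it is supported on $E$. By \cite[Theorem~1.8]{Bir12}, a $(K+\epsilon E)$-minimal model program over $B$ contracts exactly $E$. The result is klt with $K\sim0$, so $L$ has an ample model $\sX$ over $B$ by \cite{BCHM10}. It agrees with the given family over $B'$.

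By \eqref{eq l2}, the pair $(\sX,\{x_1\cdots x_k=0\})$ is lc. Thus $\pi$ is flat with slc fibers \cite[4.54--4.56]{Kol23}. The sheaves $\sO(nL)$ are Cohen--Macaulay \cite[5.25]{KM98}, hence flat over $B$. Their higher direct images vanish by the Kawamata--Viehweg theorem.
\end{proof}

\subsection{Skeleta}

A rational $\lambda\in\sigma\setminus\{0\}$ defines a monomial valuation $v_\lambda$ of $\K$, which we extend to $\overline\K$. Let $\Sk_\lambda$ be the set of valuations of $\overline\K(X)$ over $v_\lambda$ given by the geometric components of special fibers of Calabi--Yau models. These are the rational points of the essential skeleton \cite{NX16}. They are the lc places of any one Calabi--Yau model, and they do not change under extensions of valued fields. For $\lambda\in C$ they are the rational points of the dual complex of a Kulikov model, which is a sphere.

Fix a nonzero section $s_0\in E_1$ and put $v(f):=v(f/s_0^n)$ for sections $f$ of $L^n$. A basis $(\theta_p)$ of sections is \emph{orthogonal} for $v\in\Sk_\lambda$ if
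\[
v\Big(\sum c_p\theta_p\Big)=\min_p\big(v_\lambda(c_p)+v(\theta_p)\big)
\]
for all scalars $c_p$ in any valued extension field. The following facts also appear in \cite{BL26}.

\begin{lemma}\label{lemma tropical}\
\begin{enumerate}
\item Two bases that are orthogonal for all $v$ in a subset of $\Sk_\lambda$ define the same functions $v\mapsto v(\theta_p)$ on it, up to order and additive constants. The constants add up to the valuation of the determinant of the base change.
\item If $\lambda\in C$, every nonempty open subset of $\Sk_\lambda$ contains three points with the following property. For every basis of $H^0(L^n)$ orthogonal for them and all $p\ne q$, the function $v(\theta_p/\theta_q)$ is not constant on them.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $\theta'_q=\sum_p c_{pq}\theta_p$, and reorder so that $\sum_q v_\lambda(c_{qq})\le v_\lambda(\det c)$. We have $v(\theta_q')\le v_\lambda(c_{qq})+v(\theta_q)$. On the other hand $\sum v(\theta'_q)=v_\lambda(\det c)+\sum v(\theta_q)$, as one sees in the top exterior power. So all these inequalities are equalities.

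(2) Take a monomial valuation with rationally independent weights at a triple point of a Kulikov model. It does not enlarge the residue field, so the elements of an orthogonal basis for it have leading monomials that are distinct modulo powers of the uniformizer. This basis stays orthogonal at nearby points, and the functions $v(\theta_p)$ are affine there with distinct slopes. Take three affinely independent rational points nearby and apply (1).
\end{proof}

We say that $v\in\Sk_\lambda$ is \emph{invariant} if it is fixed by the decomposition group of $v_\lambda$ over $\K$.

\begin{lemma}\label{lemma invariant}
Every $v\in\Sk_\lambda$ becomes invariant after raising the level. If $v$ is invariant, then over any extension with sufficiently divisible ramification index there is a Calabi--Yau model with lattices $\{f\mid v(f)\ge0\}$.
\end{lemma}
\begin{proof}
Let $O$ be the orbit of $v$, which is finite. Over a finite extension, take a $\Q$-factorial dlt minimal model with reduced fiber on which all elements of $O$ are components. Contract the other components \cite[Theorem~1.8]{Bir12} and pass to the ample model of the closure of $\{s_0=0\}$. We obtain a Calabi--Yau model with lattices $\{f\mid v'(f)\ge0\text{ for all }v'\in O\}$. By symmetry its components are the elements of $O$. By Abhyankar's lemma and \'etale descent, it is defined as soon as the ramification index is sufficiently divisible, for instance after raising the level. This proves the second claim.

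Now apply Lemma~\ref{lemma extension} over the partial compactification of $S^\circ$ by the open toric divisor $D$ of $\lambda$. By adjunction and \cite[4.54--4.56]{Kol23}, the normalization of $\pi^{-1}(D)$ is flat over $D$ with reduced fibers. So its Stein factorization is a finite \'etale cover of $D$, with fiber $O$. Since $D$ has the homotopy type of a torus, raising the level trivializes this cover.
\end{proof}

\subsection{Existence of theta bases}

\begin{definition}
A \emph{theta basis} in degree $n$ is a basis $(\theta_p)_{p\in I_n}$ of the module $E_n\otimes A$ over $A[M]$ that is orthogonal for all $v\in\Sk_\lambda$ and all rational $\lambda\in\sigma\setminus\{0\}$.
\end{definition}

\begin{proposition}\label{proposition theta}
At a sufficiently divisible level, theta bases exist in all degrees.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $\sV=\{v_1,\dots,v_k\}$ be a set of invariant valuations $v_i\in\Sk_{\lambda_i}$ such that the $\lambda_i$ generate $\sigma$. We claim that $E_n$ has a basis orthogonal for $\sV$.

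Rescale the $\lambda_i$ to be sufficiently divisible lattice points. They define a toric morphism $\A^k\to U_\sigma$, which is the quotient by a diagonalizable subgroup $T_0\subset\G_m^k$. On $B=\A^k\times_{U_\sigma}S$, prescribe along the $i$-th coordinate hyperplane the model attached to $v_i$. Lemma~\ref{lemma extension} gives a $T_0$-equivariant vector bundle $\pi_*\sO(nL)$. Choose eigensections that form a basis at the origin. Every nonempty closed invariant subset of $B$ contains the origin, so they form a basis everywhere. After multiplication by Laurent monomials they are invariant, and they descend to a basis of $E_n$. Multiples of these elements form a basis of the lattice along the $i$-th hyperplane. So the basis is orthogonal for $v_i$.

\emph{Step 2.} Fix a rational $\lambda_0$ in the interior of $\sigma$. Choose the level so that the components of one Kulikov model over $v_{\lambda_0}$ with simplicial dual complex are invariant. Then so is all of $\Sk_{\lambda_0}$. We also arrange that there is an invariant valuation over each ray of $\sigma$. Let $\sV_0$ consist of the latter and of three points of $\Sk_{\lambda_0}$ as in Lemma~\ref{lemma tropical}(2).

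For $\sV\supset\sV_0$, let $\sA_\sV$ be the algebra of endomorphisms of $E_n\otimes A$ that do not decrease any $v\in\sV$, even after extending scalars. In a basis as in Step 1 for $\sV_0$, the algebra $\sA_{\sV_0}$ consists of the matrices $(c_{pq})$ with
\begin{equation}\label{eq order}
v_\lambda(c_{pq})\ge v(\theta_q/\theta_p)\qquad\text{for all }\lambda\text{ and all }v\in\sV_0\cap\Sk_\lambda.
\end{equation}
It is finite over $A$, and the diagonal entries lie in $A$. For $p\ne q$, the product of a $(p,q)$-entry and a $(q,p)$-entry has $v_{\lambda_0}>0$. Hence reducing the diagonal modulo the maximal ideal is a ring homomorphism $\chi:\sA_{\sV_0}\to\C^{I_n}$ whose kernel is the radical.

Let $\sV\supset\sV_0$ be finite and stable under the decomposition groups. At a higher level, Step 1 applies to $\sV$. There $\sA_\sV$ contains $|I_n|$ nonzero orthogonal idempotents, so it surjects onto $\C^{I_n}$. By averaging over the Galois group, the same holds at the original level. Finite $A$-modules are linearly compact, so the intersection $\sA$ of all $\sA_\sV$ surjects onto $\C^{I_n}$ too. Lift the standard idempotents to orthogonal idempotents of $\sA$. They are conjugate in $\sA_{\sV_0}$ to the diagonal ones, so their images are free of rank one. Generators of these images form a theta basis.
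\end{proof}

\section{The toric structure}\label{section toric}

\subsection{Arcs}

Fix theta bases in all degrees, and write $\theta_0,\dots,\theta_g$ for the one in degree one. The divisors of the sections $s=\sum a_j\theta_j$ with all $a_j\ne0$ form an open subset $\T=S^\circ\times(\G_m^{g+1}/\G_m)$ of $|L|$. Until Lemma~\ref{lemma convergence}, everything is tacitly base changed to $A$. Let
\[
V:=N_\Q\oplus\Q^{g+1}/\Q(1,\dots,1),
\]
and let $\xi_0,\dots,\xi_g$ be the images of the standard basis vectors. An arc in $\T$ has \emph{type} $w=(\lambda,w_0,\dots,w_g)\in V$ if $z^m$ and $a_j$ vanish to order $\langle m,\lambda\rangle$ and $w_j$. Its center lies over the closed point of $S$ exactly when $\lambda$ is interior to $\sigma$. We write $v_w$ for the monomial valuation given by $w$.

\begin{lemma}\label{lemma translate}
Let $\gamma$ be a holomorphic arc of type $w$ with $\lambda$ interior to $\sigma$, base changed so that it has a divisor model. Let $W$ be the product of the germ of the disc and the germ at $1$ of the torus acting on $\T$. The divisor model extends to a family of divisor models over $W$ for the arcs $t\mapsto y\cdot\gamma(t)$, whose surfaces over $t=0$ form a locally trivial family.
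\end{lemma}
\begin{proof}
Let $\pi:\sK_W\to W$ and $\sL$ be the family and the line bundle given by (K2). The sheaf $\pi_*\sL$ is locally free and commutes with base change. The order of vanishing along $t=0$ restricts to $v_w$, and the components of $\sK_W$ over $t=0$ define points of $\Sk_\lambda$. So there are integers $c_j$ such that the $t^{c_j}\theta_j$ form a basis of $\pi_*\sL$ at the generic point of $t=0$. They also form a basis over $t\ne0$, hence everywhere. Since $s$ is regular over $\gamma$, we get $w_j\ge c_j$. Therefore $s$ is regular over $W$. Its divisor contains no stratum of the central fiber, hence none of the nearby fibers.
\end{proof}

The passage from arcs to a toric variety in the next proof follows an idea of \cite[Section~9]{AE23}.

\begin{proposition}\label{proposition toric}
There is a fan $\Sigma_\sigma$ in $V_\R$ with support $\sigma\times\R^g$ such that $\sP_\sigma$ is the base change to $S$ of the toric variety of $\Sigma_\sigma$.
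\end{proposition}
\begin{proof}
Embed $\overline P_{2d}$ in a projective space. As $\Pic(\T)=0$, the classifying map is given by functions $f_i\in A[M][a^{\pm1}]$ without common zeros on $\T$. Let $\Delta$ be the convex hull of their exponents plus $\sigma^\vee$. This polyhedron has full dimension, because the map is quasi-finite on the fibers of $\T\to S^\circ$. Let $\Sigma_\sigma$ be its normal fan. On the chart of a vertex $m$ of $\Delta$, the functions $f_i/z^m$ are regular.

A point of this chart over the closed point of $S$ is the center of a formal arc in $\T$. By approximation, it is the center of a holomorphic arc $\gamma$, of type $w$ say. By Lemma~\ref{lemma translate}, the classifying map extends to $W$. So on $W$ the $f_i$ generate a principal ideal supported on $t=0$. Its order is $\min_iv_w(f_i)=\langle m,w\rangle$. Thus the $f_i/z^m$ have no common zero at the given point. By properness over $S$, they have no common zero at all. The resulting morphism to $S\times\overline P_{2d}$ pulls back $\sO(1)$ to the relatively ample bundle of $\Delta$, so it is finite.
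\end{proof}

By Abhyankar's lemma, this toric variety carries a family of stable pairs once the lattice in $V$ is replaced by a suitable sublattice of finite index. We make this replacement whenever we refer to the family.

\subsection{The fan}

For $p\in I_n$ and rational $w$ with $\lambda\ne0$, we define
\begin{equation}\label{eq psi}
\psi_p(w):=\max_{v\in\Sk_\lambda}\Big(n\min_j\big(w_j+v(\theta_j)\big)-v(\theta_p)\Big).
\end{equation}
This depends on a representative $(w_j)\in\Q^{g+1}$, but its linearity on a cone does not. On the stable model over $v_w$, the section $s$ generates $\sO(H)$ at the center of each $v\in\Sk_\lambda$. So the lattices of this model are $\{f\mid v(f/s^n)\ge0\text{ for all }v\in\Sk_\lambda\}$. They have the bases $t^{\psi_p(w)}\theta_p$, where $v_w(t)=1$.

\begin{lemma}\label{lemma psi}
The $\psi_p$ are linear on each cone of $\Sigma_\sigma$. Conversely, let $\tau\subset\sigma\times\R^g$ be a rational polyhedral cone whose image meets the interior of $\sigma$. If all $\psi_p$ are linear on $\tau$, then $\tau$ lies in a cone of $\Sigma_\sigma$.
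\end{lemma}
\begin{proof}
On an affine chart, the vector bundle $\pi_*\sO(nH)$ is diagonal in the basis $(\theta_p)$ along every toric divisor. So it is a direct sum of monomial sheaves of rank one. Being locally free, it has a basis $z^{m_p}\theta_p$. Base change to $v_w$ gives $\psi_p(w)=\langle m_p,w\rangle$.

If $\tau$ does not lie in a cone, the induced subdivision of $\tau$ has an interior wall. The complete toric curve of this wall maps nontrivially to the fiber of $\sP_\sigma$ over the closed point. If all $\psi_p$ are linear on $\tau$, all bundles $\pi_*\sO(nH)$ are trivial on the curve. Then the section ring and the section $s$ are constant along it. This contradicts the finiteness of $\sP_\sigma\to S\times\overline P_{2d}$.
\end{proof}

For a section $f$ of $L^n$, put
\begin{equation}\label{eq nu}
\nu_{j,\lambda}(f):=\min_{v\in\Sk_\lambda}v(f/\theta_j^n).
\end{equation}
Then $\nu_{j,\lambda}(\theta_p)=-\psi_p(w)$ if $w_j=0$ and the other $w_k$ are large. So this is a continuous function of $\lambda\in\sigma$, linear on the cones of a finite subdivision.

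\begin{lemma}\label{lemma convergence}
After raising the level, there is a theta basis in degree one that lies in $E_1$.
\end{lemma}
\begin{proof}
Subdivide $\sigma$ so that all $\nu_{j,\lambda}(\theta_k)$ are linear on each cone. Let $\sV$ be a finite set of valuations at which the minima \eqref{eq nu} for $f=\theta_k$ are attained over the rays of this subdivision. In the basis $(\theta_j)$, the inequalities \eqref{eq order} for $\sV$ imply those for all valuations, as one checks on monomials. So $\sA_\sV=\sA$. Step 1 of the proof of Proposition~\ref{proposition theta}, applied to $\sV$, gives a basis of $E_1$ whose projectors lie in $\sA$. This is a theta basis.
\end{proof}

From now on we use such a basis. Proposition~\ref{proposition toric} then holds over $S$ itself.

\section{Unions of planes and quadrics}\label{section planes}

In Sections~\ref{section planes} to~\ref{section flops} we assume that $\sigma$ lies in the closure of a Weyl chamber of $N$. Then $X\to S^\circ$ is smooth. Indeed, near the cusp a root of $L^\perp$ orthogonal to $\Omega$ is orthogonal to $\delta$, and no root of $N$ is orthogonal to the interior point $\Im\Omega$ of $\sigma$. We only consider points $w$, and relative interiors of cones, that lie over the interior of $\sigma$.

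\subsection{Vertices}

A \emph{vertex} of a stable limit is a zero-dimensional lc center. The vertices are the images of the triple points of a divisor model. For the stable model over $v_w$, each vertex is the center of a nonempty open subset of $\Sk_\lambda$, and the union of these subsets is dense. By Lemma~\ref{lemma tropical}(2), no function $v(\theta_j/\theta_k)$ with $j\ne k$ is constant on an open set. So exactly one of the sections $a_j\theta_j$ is nonzero at a given vertex. We call $j$ the \emph{label} of the vertex. Thus $j$ occurs as a label for $w$ if and only if $w_j+v(\theta_j)$ is the strict minimum in \eqref{eq psi} for some $v$.

By Lemma~\ref{lemma translate}, the same labels occur on the limit of every arc of type $w$. Moreover, a vertex always specializes to a vertex, necessarily with the same label. For otherwise a general section of a high power of $L$ through the limit point would contain no lc center, and this is an open condition.

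\begin{definition}
We call $w$ \emph{full} if all $g+1$ labels occur. A cone of $\Sigma_\sigma$, or of a refinement, is \emph{full} if the rational points of its relative interior are full.
\end{definition}

By specialization, a cone with a full face is full.

\begin{lemma}\label{lemma full}
Full points exist. If $w$ is full, the limit of an arc of type $w$ has exactly $g+1$ vertices. It is obtained by gluing copies of $(\P^2,\sO(1))$ and $(\P^1\times\P^1,\sO(1,1))$ along their toric boundary lines, according to a cell decomposition of the sphere.
\end{lemma}
\begin{proof}
For existence we use the variational argument familiar from Minkowski's problem. Fix $\lambda$, and let $dv$ be a Lebesgue probability measure on the skeleton. The concave function
\[
\int\min_j\big(w_j+v(\theta_j)\big)\,dv-\frac1{g+1}\sum_jw_j
\]
on $\R^{g+1}/\R$ tends to $-\infty$. It is differentiable since ties have measure zero. At a maximum, each $j$ gives the strict minimum on a set of measure $1/(g+1)$. Nearby rational points are full.

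Let $K_0$ be the central fiber of a divisor model of an arc of full type. In its dual complex, let $R$ be the graph formed by the double curves on which $L$ has positive degree. It is connected because $H$ is. Triple points in the same component of the complement of $R$ map to the same vertex. Hence $b_1(R)\ge g$.

Let $F$ be a component of $K_0$ that belongs to $R$, with boundary $D_F$ and with valency $n_F$ in $R$. If $L_F^2>0$, adjunction gives
\[
n_F\le L.D_F=L_F^2+2-2p_a(L_F)\le L_F^2+2.
\]
Otherwise $L_F$ is a multiple of a ruling and $n_F\le2$. Therefore
\[
2g-2\le2b_1(R)-2=\sum_F(n_F-2)\le\sum_FL_F^2\le2g-2,
\]
and equality holds throughout. So if $L_F^2>0$, the ample model of $F$ has sectional genus zero and is a surface of minimal degree. Its boundary is an lc anticanonical cycle of $L_F^2+2\ge3$ lines. The Veronese surface has no lines, and on a cone all lines pass through the apex. On a smooth scroll two of the lines must be sections. This leaves the plane and the smooth quadric. The chains of ruled components identify the boundary lines in pairs, according to the cell decomposition dual to $R$.
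\end{proof}

\subsection{Double lines}

Let $b_0$ be a point on the orbit of a full cone. Let $e\cong\C^*$ be a double line of the fiber $X_{b_0}$ with the vertices removed, and let $u$ be a toric coordinate on it. Near a compact annulus in $e$, the family has an equation $xy=f(u,b)$. We call $\mu_e(w):=v_w(f)$ the \emph{thickness} of $e$. It is piecewise linear on the cone.

We fix a refinement $\Sigma'$ of $\Sigma_\sigma$ such that all thicknesses are linear on each full maximal cone, and we work on its toric variety from now on. The order of $f$ along an arc exceeds the number of ruled components over $e$ in a divisor model by one. By Lemma~\ref{lemma translate}, it therefore equals $\mu_e(w)$ for every arc of type $w$. Consequently $e$ persists along the orbit, and
\[
f=q_e\,\bar f,\qquad q_e\text{ the monomial with exponent }\mu_e,\qquad \bar f(\,\cdot\,,b_0)\not\equiv0.
\]
If $x,y$ restrict to toric coordinates on $X_{b_0}$, then $\bar f(\,\cdot\,,b_0)$ is a Laurent polynomial, since the family is algebraic. We call its zeros on $e$ the \emph{focal points}.

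\begin{lemma}\label{lemma focal}
A double line has at most one focal point, counted with multiplicity.
\end{lemma}
\begin{proof}
Otherwise, for $b\in\T$ near $b_0$, the function $f(\,\cdot\,,b)$ has two zeros. They are distinct since $X_b$ is smooth. The vanishing circles of $xy=f$ over a path joining them form a sphere of square $-2$. It lies near an annulus in $e$, so it is orthogonal to $L$. It is also orthogonal to $\delta$, which is the class of a compact torus in the interior of a toric component \cite{FS86}. Its period stays bounded along an arc centered at $b_0$. So it is a root of $N$ orthogonal to an interior point of $\sigma$, a contradiction.
\end{proof}

\section{From Milnor fibers to Looijenga pairs}\label{section mirror}

\subsection{The symplectic cut}

Let $b_0$ lie on the orbit of a full cone $\rho\in\Sigma'$, and let $p$ be a vertex of $X_{b_0}$. Let $e_1,\dots,e_n$ be the branches of double lines at $p$, in cyclic order. Choose toric coordinates $u_i$ on them that vanish at $p$, so that $(u_i,u_{i+1})$ are coordinates on the corners at $p$. We scale them so that $\{\max|u_i|\le2\}$ is a very small neighborhood of $p$. The form $\Omega$ with $\int_\delta\Omega=1$ generates the relative dualizing sheaf. With the appropriate cyclic order, it restricts on $X_{b_0}$ to
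\[
\Omega_0=(2\pi\sqrt{-1})^{-2}\,d\log u_i\wedge d\log u_{i+1}.
\]

\begin{construction}\label{construction cut}
Let $b\in\T$ be close to $b_0$. We equip $X_b$ with the symplectic form $\Im\Omega$. Let $-d_i$ be the order at $u_i=0$ of the Laurent polynomial $\bar f$ of $e_i$, taken with $x=u_{i-1}$ and $y=u_{i+1}$. Near the set $\{\frac12\le|u_i|\le2,\ |u_{i\pm1}|\le2\}$, we absorb a unit into $y$ and obtain a chart
\[
x_iy_i=q_i(b)\,u_i^{-d_i}.
\]
Here $q_i$ is $q_{e_i}$ times a unit, and $x_i,y_i$ are as close to $u_{i-1},u_{i+1}$ as we like. The Laurent expansion of $\Omega/\Omega_0-1$ in $x_i,u_i$ has no constant term, by the normalization of $\Omega$. So $\Omega-\Omega_0$ has a logarithmic primitive vanishing on $X_{b_0}$. By Moser's argument we may assume that $\Omega=\Omega_0$ in each chart.

On the overlap $\frac12<|u_i|,|u_{i+1}|<2$, the transition between consecutive charts is now symplectic and $C^1$-close to the identity. After rescaling the two coordinates by real constants close to $1$, its flux vanishes, so it is Hamiltonian. We change one chart by a cut-off of this Hamiltonian map. Then the transition is just a rescaling near the torus $|u_i|=|u_{i+1}|=1$.

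The hypersurfaces $|u_i|=1$ now bound a compact connected region $\sM_b\subset X_b$, the Milnor fiber of $p$. The functions $\log|u_i|$ generate circle actions near its boundary, and the corners are standard toric corners. Collapsing the circles $\{u_i=\mathrm{const},\ |x_i|=\mathrm{const}\}$ in the boundary gives a closed symplectic four-manifold $(Z,\omega_b)$. It contains a cycle $D=D_1+\dots+D_n$ of symplectic spheres. By the usual toric formulas, $D_i$ has normal degree $d_i$ and area $-\frac1{2\pi}\log|q_i|+O(1)$.
\end{construction}

The form $\Re\Omega$ trivializes the symplectic canonical bundle of $\sM_b$, and near the boundary it is the torus-invariant trivialization. Hence $c_1(Z)=[D]$, so $(Z,D,\omega_b)$ is a symplectic Looijenga pair. By the theorem of Li and Mak \cite{LM16,LM18}, every such pair is symplectic deformation equivalent to a K\"ahler one. For $n=1$ we apply this after a small corner blow-up. We may thus regard $(Z,D)$ as a generic Looijenga pair. The class $[\omega_b]$ lies in the positive cone and is positive on the $D_i$. It is also positive on all $(-1)$-curves, since exceptional classes are represented by symplectic spheres throughout a deformation. So $[\omega_b]$ is nef.

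\begin{lemma}\label{lemma triple point}
Let $d_e,d_e'$ be the normal degrees at the two ends of a double line $e$. Then
\[
d_e+d_e'=-2+\#\{\text{focal points on }e\}+\#\{\text{sides of }e\text{ that are quadrics}\}.
\]
\end{lemma}
\begin{proof}
At the other end, the coordinate on $e$ is $1/u$. The coordinate $x$ is replaced by $x/u$ on a plane and is unchanged on a quadric, and likewise for $y$. The top degree of $\bar f$ is $-d_e$ plus the number of focal points. Substituting in $xy=q_e\bar f$ gives the formula.
\end{proof}

\subsection{Periods}

The divisor $H$ meets each double line transversally in one point. Let $c_i\subset H_b$ be a small circle around this point of $e_i$, on the branch on the side of $x_i$. A cylinder running close to $e_i$ on that side joins $c_i$ to one of the collapsed circles. A class $\beta\in H_2(Z,\Z)$ is represented by a surface transversal to $D$. Together with the cylinders, it gives a chain $\tilde\beta$ in $X_b$ with boundary $\sum(\beta.D_i)c_i$. The kernel of $H_2(Z\setminus D)\to H_2(Z)$ is generated by $\delta$, so $\tilde\beta$ is unique up to multiples of $\delta$. We put
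\[
\Pi_\beta(b):=\exp\Big(2\pi\sqrt{-1}\int_{\tilde\beta}\Omega\Big).
\]
Periods of this kind are used in \cite{RS20}. The function $\Pi_\beta$ is locally holomorphic in $b$, and
\begin{equation}\label{eq period area}
-\tfrac1{2\pi}\log|\Pi_\beta(b)|=\omega_b(\beta)+O(1).
\end{equation}
We write $Z_j$ for the surface attached to the vertex with label $j$. We write $D_{jk}\subset Z_j$ for the sum of the boundary curves whose double line leads to the vertex with label $k$.

\begin{proposition}\label{proposition periods}
There are linear maps $\omega_j:V\to H^2(Z_j,\Q)$ such that near $b_0$ each $\Pi_\beta$ is a unit times the monomial with exponent $w\mapsto\omega_j(w).\beta$. They have the following properties.
\begin{enumerate}
\item For $w\in\rho$, the class $\omega_j(w)$ is nef and $\omega_j(w).D_i=\mu_{e_i}(w)$.
\item For rational $w\in\rho$ we have $\sum_j\omega_j(w)^2=\lambda^2$. Moreover, $\omega_j(w)^2>0$ if and only if the label $j$ occurs for $w$.
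\item If $\rho$ is maximal, then $\omega_j(\xi_k)=D_{jk}$ for $k\ne j$, and $\omega_j(\xi_j)=-\sum_{k\ne j}D_{jk}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that the local monodromy acts trivially on $H_2(Z)$. It fixes the $D_i$ and acts trivially on $\delta^\perp/\delta$. Let $D^\perp$ be the orthogonal complement of all $D_i$. The natural map $D^\perp\to\delta^\perp/\delta$ preserves the intersection form and the symplectic area. A nonzero isotropic class in the hyperbolic lattice $H_2(Z)$ has nonzero area, so this map is injective. Hence the monodromy is the identity on the span of $D^\perp$ and the $D_i$. This span is either everything or the orthogonal complement of an isotropic line. In both cases the monodromy is the identity.

So $\Pi_\beta$ is single valued and invertible on $\T$ near $b_0$. For $\beta$ in the positive cone it is bounded by \eqref{eq period area}. It then extends holomorphically with divisor supported on the boundary, so it is a monomial times a unit. Such $\beta$ generate $H_2(Z)$. This defines $\omega_j$. Along an arc of type $w\in\rho$ centered near $b_0$, we get
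\[
[\omega_b]=-\tfrac1{2\pi}\log|t|\cdot\omega_j(w)+O(1),
\]
and (1) follows.

Put $T=-\frac1{2\pi}\log|t|$. The integral of $(\Im\Omega)^2$ is $\omega_j(w)^2T^2+O(T)$ over the $j$-th Milnor fiber and $\lambda^2T^2+O(T)$ over $X_b$. In a divisor model of the arc, each triple point contributes a positive multiple of $T^2$, and the rest contributes $O(T)$. The triple points map to the vertices of the limit. Each of these lies near a vertex of $X_{b_0}$ and has the same label. This proves (2).

For (3), move $b$ along the loop $a_k\mapsto\zeta a_k$ with $|\zeta|=1$. By the proof of Lemma~\ref{lemma psi}, this circle action lifts to the family of polarized surfaces. So we may keep $X_b$ and the Milnor fibers fixed and move only $H$. On a double line joining labels $j\ne l$, a toric coordinate is $u=\theta_l/\theta_j$, and $H$ is the point $u=-a_j/a_l$. On a line with both ends labeled $j$, all other $a_l\theta_l$ vanish, so this point does not move. Dragging the circles $c_i$ along shows that $\Pi_\beta$ has the same winding number as $\prod_i u_i(H)^{-\beta.D_i}$, that is, as $\prod_{l\ne j}(a_l/a_j)^{\beta.D_{jl}}$. The sign is fixed by \eqref{eq period area}, since moving the $i$-th cut outwards adds a positive multiple of $D_i$ to $[\omega_b]$.
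\end{proof}

\subsection{Crossing a wall}

We indicate the cone by a superscript. A full maximal cone is \emph{simple} if the fiber over its fixed point has neither quadrics nor focal points.

\begin{proposition}\label{proposition wall}
Let $\rho$ be a full wall between maximal cones $\tau,\tau'$ of $\Sigma'$, with $\tau$ simple. Then $\tau'$ is simple. The surfaces $Z_j^\tau$ and $Z_j^{\tau'}$ are blow-ups of the $Z_j^\rho$, with the following centers.
\begin{enumerate}
\item For each quadric $\kappa$ over $\rho$, one blows up the two corners at the ends of one diagonal for $\tau$, and those of the other diagonal for $\tau'$.
\item For each focal point $\kappa$ over $\rho$, one blows up an interior point of the boundary curve at one end of its double line for $\tau$, and at the other end for $\tau'$.
\end{enumerate}
For all $w\in V$, the classes $\omega_j^\tau(w)$ and $\omega_j^{\tau'}(w)$ have the same pushforward to $Z_j^\rho$. Their degrees on the exceptional curves of $\kappa$ are $m_\kappa(w)$ and $-m_\kappa(w)$, where $m_\kappa$ is a linear form vanishing on $\rho$.
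\end{proposition}
\begin{proof}
The orbit of $\rho$ is $\C^*$, with closure $\P^1$. Let $b_1\in\P^1$, and let $b_0\in\C^*$ be close to $b_1$. The Milnor fiber at a vertex of $X_{b_1}$ contains the one at the nearby vertex of $X_{b_0}$. The region between them is covered by toric charts and charts $xy=q\bar f(u)$, and the two cuts differ in two ways only.

First, a double line of $X_{b_1}$ may be smoothed in $X_{b_0}$. It is then the diagonal of a quadric $x_iy_i=q_iu_i$, so $d_i=-1$, and cutting along $|u_i|=1$ is a corner blow-up. Second, a focal point of $X_{b_0}$ may lie in $|u_i|<1$. It is a Lefschetz critical point of $u_i$ whose vanishing cycle is the collapsed circle. Its thimble closes up to a $(-1)$-sphere $E$ meeting $D_i$ once, and this is an interior blow-up \cite[Section~5.4]{Sym03}. By integrating over the thimble, the restriction of $\Pi_E$ to the orbit is $u_i(\kappa)/u_i(H)$.

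If $b_1\in\C^*$, neither case occurs for $b_0$ close enough. Double lines persist along the orbit. A focal point cannot tend to a vertex, since $\Pi_E$ is a monomial times a unit near $b_1$ and so cannot have an isolated zero on the orbit.

Each focal point therefore defines an invertible regular function $u(\kappa)/u(H)$ on $\C^*$. So does each quadric: if $H$ has the equation $c_{00}+c_{10}x+c_{01}y+c_{11}xy$ on it, take $c_{10}c_{01}/c_{00}c_{11}$. This function tends to $0$ or $\infty$ exactly when the quadric breaks along one or the other diagonal. In that case it, or its inverse, is a unit times the monomial $q_e$ of the diagonal. Since $\tau$ is simple, each of these functions is nonconstant. Up to inversion it is a multiple of a monomial $z^{m_\kappa}$ vanishing at the fixed point of $\tau$, so it has a pole at the fixed point of $\tau'$. Thus every $\kappa$ degenerates at $\tau'$ in the opposite way. The fiber over $\tau'$ has no focal points either. One on a persisting line would deform along the orbit, and the diagonal of a smooth quadric has none. This proves everything except the claim on pushforwards.

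Let $\beta\in H_2(Z_j^\rho)$. The circles bounding $\tilde\beta$ belong to double lines that persist over $\P^1$, and they lie in the smooth locus of $H$ on all these fibers. So $\Pi_\beta$ continues analytically over $\T$ along a neighborhood of $\P^1$. Near the two fixed points it is the period of the pullback of $\beta$ to $Z_j^\tau$ and $Z_j^{\tau'}$. The exponent of a period is given by its winding numbers along the orbits of the compact torus. These do not change along the neighborhood, so the two exponents agree.
\end{proof}

\section{Walls and flops}\label{section flops}

\subsection{The mirror of a maximal cone}

\begin{definition}
Let $h:V\to\Pic(\sY)_\Q$ be linear, and identify the Picard groups of all models of the DNV family by strict transform. A simple cone $\tau$ is \emph{matched} with a model $\sY_\tau$ if $h(\tau)$ is nef on $\sY_\tau$ and the following holds. The dual complex of the central fiber is the triangulation formed by the planes over $\tau$. There are isometries $H^2(Z_j^\tau,\Z)\cong\Pic(Y_j^\nu)$ that respect the boundary curves and send $\omega_j^\tau(w)$ to $h(w)|_{Y_j^\nu}$ for all $w\in V$.
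\end{definition}

\begin{proposition}\label{proposition start}
Let $\tau\in\Sigma'$ be a full maximal cone. There are a model $\sY$ of the DNV family of degree $2d$ and an isomorphism $h:V\to\Pic(\sY)_\Q$ such that $\tau$ is matched with $\sY$. We have $h(\xi_j)=Y_j$, and $h$ induces an isometry $N\cong\Pic(\sY_\eta)$.
\end{proposition}
\begin{proof}
Choose a diagonal in each quadric and an end for each focal point, and blow up the $Z_j^\tau$ as in Proposition~\ref{proposition wall}. By Lemma~\ref{lemma triple point}, the resulting pairs satisfy the triple point formula. Let $\sY$ be the maximal Kulikov model from Section~\ref{section models}. Let $h(w)$ be the tuple of the pullbacks of the $\omega_j^\tau(w)$. By Proposition~\ref{proposition periods}(1) and \eqref{eq pic}, it lies in $\Pic(\sY)_\Q$ for rational $w\in\tau$, hence for all $w\in V$.

By Proposition~\ref{proposition periods}(2) we have $r(h(w))^2=\lambda^2$. So $r\circ h$ induces an isometry $N_\Q\cong\Pic(\sY_\eta)_\Q$. Next, $\omega_j(\sum c_k\xi_k)=\sum_k(c_k-c_j)D_{jk}$. If $c$ is not constant, this is nonzero for a vertex $j$ where $c$ is maximal and which has a neighbor with a smaller value. So $h$ is injective, and it is bijective by dimension.

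For $w$ interior to $\tau$, the class $h(w)$ is nef and big on generic deformations of the $Y_j^\nu$. Reflections in interior $(-2)$-curves are monodromy operators and preserve the generic nef cone \cite{Fri15}. After composing our isometries with such reflections, $h(w)$ is nef on $\sY$ for all $w$ in an open subset of $\tau$. By Lemma~\ref{lemma projective} these classes are ample. They have degree zero on the curves we blew up, so there were none. Thus $\tau$ is simple, and Proposition~\ref{proposition periods}(3) says that $h(\xi_j)=Y_j$.

Let $(\beta_j)\in\Pic(\sY)$. The two ends of a double line induce opposite orientations on its circle. So the chains $\tilde\beta_j$ can be joined along the double lines to a cycle $\beta$ on $X_b$. We can make it disjoint from $H$ and from a torus of class $\delta$, so it defines an element of $N$. By \eqref{eq period area}, $h(w).(\beta_j)=\lambda.\beta$ for $w\in\tau$. Hence our isometry maps $\Pic(\sY_\eta)$ into $N$. The discriminants are $2d/k^2$ and $2d$, so $k=1$ and the lattices agree. In particular, $\sY$ is a model of the DNV family of degree $2d$.

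Finally, an interior $(-2)$-curve on $Y_j^\nu$, extended by zero, gives a root of $N$. Its degree on $h(w)$ does not change sign over $\sigma$. So all of $h(\tau)$ is nef.
\end{proof}

We fix $\sY$ and $h$, and identify $V$ with $\Pic(\sY)_\Q$. The interior of $\sigma$ then lies in the ample cone of $\sY_\eta$.

\begin{proposition}\label{proposition propagate}
Let $\tau$ be matched with $\sY_\tau$, and let $\rho=\tau\cap\tau'$ be a wall that meets the interior of $\Mov$. Then $\rho$ is full, and $\tau'$ is matched with a model $\sY_{\tau'}$. This model is obtained from $\sY_\tau$ by one type II flop for each quadric over $\rho$ and one type I flop for each focal point.
\end{proposition}
\begin{proof}
Let $w_0$ be a rational point in the relative interior of $\rho$ and in the interior of $\Mov$. It defines a small contraction, so it has positive square on all components. By Proposition~\ref{proposition periods}(2), $\rho$ is full, and Proposition~\ref{proposition wall} applies. Every vertex over $\rho$ lies on a double line, so $w_0$ has positive degree on the anticanonical cycle of each $Y_j^\nu$.

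Consider the curves on $Y_j^\nu$ of degree zero for $w_0$. Those in the boundary belong to diagonals and are $(-1)$-curves. The others are negative, and they are not $(-2)$-curves since $r(w_0)$ is ample. So all of them are $(-1)$-curves, and they are disjoint by the Hodge index theorem. The exceptional class of a focal point is effective by Riemann--Roch and has degree zero, so it is one of these curves.

Thus each $\kappa$ defines a curve of type I or II in $\sY_\tau$. These curves are disjoint, because a plane lies in at most one quadric, a diagonal has no focal point, and any other double line has at most one by Lemma~\ref{lemma focal}. Let $\sY_{\tau'}$ be the maximal Kulikov model obtained by flopping all of them. On the components, this performs the blow-downs and blow-ups of Proposition~\ref{proposition wall}. The strict transform of a divisor class keeps its pushforwards to the blown down components, and its degrees on the flopped curves change sign; compare \cite[Section~6]{HL25}. By Proposition~\ref{proposition wall}, we obtain isometries under which $w$ restricts to $\omega_j^{\tau'}(w)$.

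It remains to show that $w\in\tau'$ is nef on $\sY_{\tau'}$, for then this model is projective by Lemma~\ref{lemma projective}. We know that $w_0$ is nef on it. The degree of $w$ on a boundary curve is a thickness. On an interior $(-2)$-curve it has the same sign as the degree of $w_0$. Any other curve $\alpha$ satisfies $\alpha^2-K.\alpha\ge0$ and $w_0.(K-\alpha)<0$. As $\omega_j^{\tau'}(w_0)$ is nef, Riemann--Roch shows that $\alpha$ is effective on $Z_j^{\tau'}$. So $w.\alpha\ge0$ by Proposition~\ref{proposition periods}(1).
\end{proof}

\subsection{Comparison of the fans}

\begin{theorem}\label{theorem fans}
Let $\sY$ be a model of the DNV family of degree $2d$. There is an isometry $N\cong\Pic(\sY_\eta)$ with the following property. For every rational polyhedral cone $\sigma$ of full dimension in the nef cone, it lifts to an isomorphism $V\cong\Pic(\sY)_\Q$ with $\xi_j\mapsto Y_j$ such that:
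\begin{enumerate}
\item $\Sigma_\sigma$ is the restriction of $\Sec(\sY)$ to $r^{-1}(\sigma)$.
\item If $w$ lies over the interior of $\sigma$ and is nef on a model $\sY'$, then the label $j$ occurs for $w$ if and only if $(w|_{Y'_j})^2>0$.
\item If moreover $w$ is ample on $\sY'$, then the limit of an arc of type $w$ is the union of planes given by the dual complex of the central fiber of $\sY'$. The line dual to a double curve $D$ has thickness $w.D$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first fix $\sigma$ and work over its interior. By Lemma~\ref{lemma full} and Proposition~\ref{proposition start}, there is a matched cone. Since $\Mov$ is convex, Proposition~\ref{proposition propagate} shows that $\Mov$ is the union of the matched cones. Now (2) and (3) follow from Proposition~\ref{proposition periods}.

Let $\rho$ be a wall between two matched cones. If there is no quadric over $\rho$, the stable pair is constant along the curve of $\rho$. Indeed, a plane with four general lines is rigid, and the gluings are determined by the vertices and by $H$. If there is a quadric, the pair varies. So $\rho$ lies in a wall of $\Sigma_\sigma$ exactly when a double curve is flopped, that is, exactly when it lies in a wall of $\Sec(\sY)$. Hence the two fans induce the same subdivision of $\Mov$.

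Now let $w$ be any rational point, and write $w=w^++\sum n_j\xi_j$ as in \eqref{eq zariski}. If $n_j>0$, then by (2) the label $j$ does not occur for $w^+$. The minimum in \eqref{eq psi} is attained by labels on a dense subset of $\Sk_\lambda$, hence everywhere. So it is the same for $w$ and $w^+$. Also, $\psi_j(w)=w_j$ for full $w$, and therefore on all of $\Mov$. We conclude that
\[
\psi_p(w)=\psi_p(w^+)\quad\text{for all }p,\qquad\psi_j(w)=w_j-n_j\quad\text{for }j=0,\dots,g.
\]
Compare this with \eqref{eq zariski}. The $n_j$ are linear on the cones of both fans, so $\Mov$ is a union of cones of either fan. All $\psi_p$ are linear on a cone if and only if $w\mapsto w^+$ is linear on it and all $\psi_p$ are linear on its image. The same holds for the $o_v$. By Lemma~\ref{lemma psi} and the convexity of the $o_v$, in both cases the last condition says that the image lies in a cone of the common subdivision of $\Mov$. This proves (1).

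It remains to make the isometry independent of $\sigma$. An isometry that works for $\sigma$ works for its subcones, since theta bases restrict. So does its composition with an automorphism of $\sY_\eta$. By the Torelli theorem, the isometries that map a fixed Weyl chamber to the ample cone form finitely many orbits under these automorphisms. Exhaust the rational points of the closed chamber by an increasing sequence of cones $\sigma$. One orbit works for infinitely many of them, hence for all.
\end{proof}

\section{The GHKS compactification}\label{section ghks}

Let $d$ be square free, and identify $N$ with $\Pic(\sY_\eta)$ as in Theorem~\ref{theorem fans}. A \emph{cusp model} for the component $Y_j$ is a birational contraction $\sY\dashrightarrow\sY'$ to a projective $\Q$-factorial model of $\sY_\eta$ that contracts exactly the other components. The nef cones of the cusp models for $Y_j$ subdivide the nef cone of $\sY_\eta$. The \emph{GHKS semifan} is the common refinement of these $g+1$ subdivisions, extended by the Weyl group \cite{HLL20}. We only use that each of its cones inside the nef cone is nef on some cusp model for each $j$.

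\subsection{The canonical limit}

Let $\lambda\in\overline C$ be rational and nonzero. The valuation $\nu_{j,\lambda}$ from \eqref{eq nu} describes the stable model of the pair $(X,\{\theta_j=0\})$. There is no preferred index $j$, so we take the mean of these $g+1$ models.

\begin{definition}\label{definition canonical}
Fix a generator of $\det H^0(L)$, and scale the $\theta_j$ so that $\theta_0\wedge\dots\wedge\theta_g$ is this generator. Let $\sR_{\lambda,n}$ be the lattice spanned by the sections $f$ of $L^n$ with $\sum_j\nu_{j,\lambda}(f)\ge0$. We put $\sR_\lambda:=\bigoplus_n\sR_{\lambda,n}$.
\end{definition}

This is an algebra. By Lemma~\ref{lemma tropical}(1), it depends neither on the theta basis nor on the chart. In degrees divisible by $g+1$, we regard it as an algebra of sections of powers of $L^{g+1}\otimes\det H^0(L)^{-1}$. Then it does not depend on the generator either. So it is intrinsically attached to the polarized K3 surface over the valued field. In theta bases it is spanned by the elements
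\begin{equation}\label{eq mean}
t^{\phi_p(\lambda)}\theta_p,\qquad\text{where }\phi_p(\lambda):=-\frac1{g+1}\sum_j\nu_{j,\lambda}(\theta_p),
\end{equation}
provided the $\phi_p(\lambda)$ lie in the value group. For fixed $\lambda$ these numbers have a common denominator, since the $g+1$ stable models are defined over one finite extension. So the proviso holds after raising the level.

\subsection{The universal family}

\begin{theorem}\label{theorem ghks}
Let $d$ be square free and let $\Sigma$ be a $\Gamma$-admissible fan refining the GHKS semifan. For sufficiently divisible $\ell$, the family of K3 surfaces over $F(\ell)$ extends to a flat projective $\Gamma/\Gamma(\ell)$-equivariant family of slc surfaces with trivial dualizing sheaf over the toroidal compactification $\overline{F(\ell)}{}^{\Sigma}$. Its pullback to the valuation $v_\lambda$ is $\Proj\sR_\lambda$ for every rational $\lambda\in\overline C\setminus\{0\}$. In particular, these families are compatible with refinements of $\Sigma$ and with raising the level.
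\end{theorem}
\begin{proof}
Let $\sigma_0\in\Sigma$ be a maximal cone. We first show that the functions $\lambda\mapsto\nu_{j,\lambda}(\theta_p)$ are linear on $\sigma_0$. Using the Weyl group, we may assume that $\sigma_0$ is nef, and we apply Theorem~\ref{theorem fans} to it. Let $\sY'$ be a cusp model for $Y_j$ on which $\sigma_0$ is nef. It is dominated by a model $\sY''$ of the DNV family. Pulling back gives a linear section $\lambda\mapsto w(\lambda)$ of $r$ that maps $\sigma_0$ into the nef cone of $\sY''$, hence into a cone of $\Sigma_{\sigma_0}$. The components other than $Y_j$ are contracted. So for interior $\lambda$, the only label for $w(\lambda)$ is $j$. Therefore
\[
\nu_{j,\lambda}(\theta_p)=n\,w_j(\lambda)-\psi_p(w(\lambda)).
\]
This is linear by Lemma~\ref{lemma psi}, and linearity extends to the boundary by continuity. It holds for any choice of theta bases, since the projectors of two such bases are conjugate in $\sA$.

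There are finitely many orbits of cones. So we can raise the level until, on every maximal cone, all $\phi_p$ are given by elements of $M$. Every boundary divisor of $\overline{F(\ell)}{}^\Sigma$ comes from a ray $\lambda$ at some zero-dimensional cusp. Since $\sR_\lambda$ is intrinsic, it descends to the local ring of the divisor, and it does not depend on the cusp or the ray used. We obtain an equivariant sheaf $\sR$ of graded algebras by taking the sections over $F(\ell)$ that lie in these lattices. Its graded pieces are reflexive.

We describe $\sR$ over the chart of $\sigma_0$. Choose a larger cone $\sigma$ whose interior contains $\sigma_0\cap C$. We may assume that the level admits theta bases for $\sigma$. The space $B_0:=U_{\sigma_0}\times_{U_\sigma}S_\sigma$ contains all points of the chart that lie over the cusp. By \eqref{eq mean} and reflexivity, $\sR$ is free over $B_0$ with basis $z^{\phi_p}\theta_p$. In particular it is flat, and it pulls back to $\sR_\lambda$ for all rational $\lambda\in\sigma_0\setminus\{0\}$.

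Let $\lambda_1,\dots,\lambda_k$ be sufficiently divisible generators of $\sigma_0$. Consider the toric morphism $\A^{k(g+1)}\to U_{\sigma_0}$, with coordinates $x_{ij}$, that sends the $(i,j)$-th basis vector to $\lambda_i$, and base change it to $B_0$. Along $x_{ij}=0$ we prescribe the stable model of $(X,\{\theta_j=0\})$. Lemma~\ref{lemma extension} gives a flat projective family of slc surfaces with trivial dualizing sheaf. Its section algebra has the basis
\[
\theta_p\prod_{i,j}x_{ij}^{-\nu_{j,\lambda_i}(\theta_p)}.
\]
On the diagonal $\A^k$ given by $x_{i0}=\dots=x_{ig}$, this is the pullback of $\sR$. The map $\A^k\to U_{\sigma_0}$ is a quotient by a diagonalizable group, and in particular it is surjective. Hence $\sR$ is finitely generated over $B_0$, and the fibers of $\Proj\sR$ are slc with trivial dualizing sheaf.

It follows that $\Proj\sR_\lambda$ is a Calabi--Yau model for every ray, including the isotropic ones. Away from the zero-dimensional cusps, the compactification is smooth with smooth boundary. There the theorem follows from Lemma~\ref{lemma extension}. Finally, the pullback of $\sR$ to a refinement, or to a higher level, is locally free and has the lattices $\sR_\lambda$ along all boundary divisors. So it is the algebra constructed there.
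\end{proof}

\end{document}
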